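\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\cX{\mathcal{X}}
\def\cO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\bk{\mathbf{k}}
\def\bL{\mathbf{L}}
\def\bM{\mathbf{M}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Spec{\operatorname{Spec}}
\def\tr{\operatorname{tr}}
\def\Tr{\operatorname{Tr}}
\def\ord{\operatorname{ord}}

\begin{document}

\title[Short exceptional collections and orbifolds of Fano type]{Short exceptional collections, Dubrovin's conjecture and orbifolds of Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}

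\begin{abstract}
We prove that a projective orbifold of dimension $n$ is of Fano type if its diagonal can be built from external products in $n+1$ steps. In particular, a variety with a full exceptional collection of $n+1$ blocks is rationally connected, as Dubrovin's conjecture predicts, and it is a Mori dream space. A variety with a full exceptional collection of length $n+1$ is Fano. The exceptional objects may be arbitrary complexes. In dimension one the condition on the diagonal singles out the Fano orbifold curves, whose Gromov--Witten theory is governed by the ADE-Toda hierarchies. The proof rests on a formula for the tautological form on the canonical bundle as a trace in a representation of a quiver.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Milanov, Shen and Tseng \cite{MST} studied the orbifold lines $\PP^1_{a_1,a_2,a_3}$ with $1/a_1+1/a_2+1/a_3>1$. They identified the Milnor lattice of the mirror with the $K$-group of the orbifold, and they used the resulting affine root system to construct Hirota equations for the Gromov--Witten invariants. The elliptic orbifold lines have since been treated by Milanov \cite{Mi}. For general targets, \cite{MST} proposes a $\Gamma$-conjecture for the Milnor lattice, together with a refinement in which vanishing cycles come from exceptional objects. Behind this proposal is Dubrovin's conjecture \cite{Du}: a Fano manifold has generically semi-simple quantum cohomology if and only if its derived category has a full exceptional collection. Bayer \cite{Ba} suggested that the Fano hypothesis is unnecessary (see also \cite{HMT}). The quantitative form of the conjecture is Gamma conjecture II \cite{GGI}, and we refer to \cite{HKLS} for recent progress on it.

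These conjectures are usually checked by computing both sides for a given variety. Much less is known about what the existence of a full exceptional collection implies by itself. A basic prediction is that the variety is rationally connected. Indeed, if it is not, then all genus-$0$ invariants with two point insertions vanish, so the point class has quantum square zero and the quantum cohomology is not semi-simple. The $K$-group cannot detect this property, because there are Barlow surfaces, which are of general type, with an exceptional collection that forms a basis of $K$-theory \cite{BGKS}. Lin and Zhang \cite{LZ1} proved that a surface with a full exceptional collection of line bundles is rational, and they study the question further in \cite{LZ2}. In higher dimension even stable rationality can fail \cite{Irr}. To our knowledge, rational connectedness is open.

We settle this prediction, in all dimensions and in a stronger form, for the shortest possible collections.

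\subsubsection{Orbifolds of Fano type}
By a \emph{projective orbifold} we mean a connected smooth proper Deligne--Mumford stack $\cX$ over $\C$, of dimension $n\geq 1$, with trivial generic stabilizer and projective coarse space $X$. Smooth projective varieties are included. We denote by $K$ the canonical bundle of $\cX$. Its class is the pullback of $K_X+B$, where
\[
B=\sum_i\Big(1-\frac{1}{r_i}\Big)B_i
\]
and $r_i$ is the order of the generic stabilizer along the prime divisor $B_i\subset X$. We say that $\cX$ is \emph{of Fano type} if there is an effective $\Q$-divisor $B'$ such that $(X,B+B')$ is Kawamata log terminal (klt) and $-(K_X+B+B')$ is ample.

This condition has strong consequences. The variety $X$ is rationally connected \cite{Zh,HM} and it is a Mori dream space \cite[Corollary 1.3.2]{BCHM}. The orbifold fundamental group of $\cX$ is finite \cite{Br}.

\subsubsection{Short diagonals}
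Let $D(\cX)$ be the bounded derived category of coherent sheaves, and let $\cO_\Delta\in D(\cX\times\cX)$ be the pushforward of $\cO_\cX$ along the diagonal. We say that $\cX$ has a \emph{short diagonal} if there are exact triangles
\begin{equation}\label{filtration}
P_{k-1}\longrightarrow P_k\longrightarrow Q_k\longrightarrow P_{k-1}[1],\qquad 0\leq k\leq n,\quad P_{-1}=0,
\end{equation}
in $D(\cX\times \cX)$ with the following two properties.
\begin{enumerate}
\item Each $Q_k$ is a finite direct sum of external products $F\boxtimes G$ with $F,G\in D(\cX)$.
\item The object $\cO_\Delta$ is a direct summand of $P_n$.
\end{enumerate}
In the terminology of Ballard and Favero \cite{BF}, the diagonal dimension of $\cX$ is at most $n$. It is never smaller than $n$.

A \emph{block} of an exceptional collection is a set of consecutive members with no morphisms of any degree between distinct objects. A full exceptional collection with $n+1$ blocks gives a short diagonal (Lemma \ref{blocks}). Such collections exist on projective spaces, quadrics and Grassmannians. Every smooth projective toric variety also has a short diagonal \cite{HHL}.

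\subsubsection{The main result}
\begin{theorem}\label{main}
A projective orbifold with a short diagonal is of Fano type.
\end{theorem}

\begin{corollary}\label{cor-blocks}
Let $\cX$ be a projective orbifold of dimension $n$. Suppose that $D(\cX)$ has a full exceptional collection with $n+1$ blocks, or a tilting complex whose endomorphism algebra has global dimension at most $n$. Then $\cX$ is of Fano type. In particular, $X$ is a rationally connected Mori dream space and $\cX$ has finite fundamental group.
\end{corollary}

A full exceptional collection on a smooth projective $n$-fold has at least $n+1$ members. Galkin, Katzarkov, Mellit and Shinder \cite{GKMS} call the variety a \emph{minifold} if this bound is attained. They classified the minifolds of dimension at most $4$, and all minifolds have been expected to be Fano.

\begin{corollary}\label{cor-mini}
Every minifold is Fano, so there are finitely many deformation families of minifolds in each dimension. A smooth projective variety that has the Betti numbers of $\PP^n$ and is not Fano has neither a full exceptional collection nor generically semi-simple quantum cohomology.
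\end{corollary}

Thus Bayer's form of Dubrovin's conjecture holds for all fake projective spaces of general type. In dimension one we recover the targets of \cite{MST}.

\begin{corollary}\label{cor-curves}
A projective orbifold curve has a short diagonal if and only if it is $\PP^1_{a_1,a_2,a_3}$ with $1/a_1+1/a_2+1/a_3>1$.
\end{corollary}

These results fall short of the general conjectures. We do not prove that the quantum cohomology in Corollary \ref{cor-blocks} is semi-simple, and we do not treat collections with more than $n+1$ blocks. With $n+2$ blocks the Fano type conclusion is already false (Section \ref{sharp}).

The closest earlier result is due to Bondal and Polishchuk \cite{BP}, who proved that an $n$-fold with a full exceptional collection of $n+1$ \emph{sheaves} is Fano (see also \cite{Po}). The relation between tilting objects of global dimension $n$ and the anticanonical bundle is studied in \cite{BF,BH,HIMO}. Olander \cite{Ol} proved that a curve of positive genus does not have a short diagonal. The klt part of Theorem \ref{main} has a precedent in the results of Stafford--Van den Bergh \cite{SV} and Ingalls--Yasuda \cite{IY} on centers of non-commutative resolutions. Those results concern ordinary algebras that are finite over their centers. For a collection of complexes no such algebra is available, and our argument is different.

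\subsubsection{Outline of the proof of Theorem \ref{main}}
The triangles \eqref{filtration} give maps $Q_k\to Q_{k-1}[1]$. The diagonal gives one more map, from $Q_0$ to $Q_n$, twisted by the canonical bundle. Their components on the second factor of $\cX\times\cX$ define a representation $\rho$ of a quiver at the generic point. The traces of its closed paths are global sections of powers of $K^{-1}$.

The key step is Proposition \ref{trace-formula}. It writes the tautological $n$-form $\theta$ on the total space of $K$ as a sum of terms $\tr(\rho_0\,d\rho_1\wedge\cdots\wedge d\rho_n)$, where the $\rho_k$ are matrices of $\rho$ in \emph{arbitrary} bases. We then choose the bases in two ways. In the first, the relevant matrix entries are algebraic over the traces, and $d\theta\neq 0$ shows that $K^{-1}$ is big. In the second, the entries are integral at a given valuation, and the regularity of $d\theta$ gives the klt inequality.

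Some ingredients have precedents. The fact that a product of $n$ tangent vectors must cross every step of \eqref{filtration} is a form of the argument behind lower bounds for dimensions of categories \cite{Ro}. Closed chains of morphisms twisted by $K^{-1}$ occur in Kuznetsov's theory of heights \cite{Ku}. Formulas for Atiyah classes in terms of derivatives of differentials go back to \cite{AL}.

Section \ref{sec-quiver} constructs the representation and Section \ref{sec-trace} proves the trace formula. The theorem and its corollaries are deduced in Section \ref{sec-main}. Section \ref{sec-ex} discusses $\PP^1_{2,2,2}$ and the sharpness of the hypotheses.

\section{The diagonal and the anticanonical ring}\label{sec-quiver}

\subsection{Exceptional collections and tilting complexes}
All objects of $D(\cX)$ are perfect complexes. We write $\Hom^*$ for the graded space of morphisms of all degrees. We will use the K\"unneth formula
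\begin{equation}\label{kunneth}
\Hom^*(F\boxtimes G,F'\boxtimes G')=\Hom^*(F,F')\otimes_\C\Hom^*(G,G'),
\end{equation}
and the fact that external products generate $D(\cX\times\cX)$ as a thick subcategory \cite{BFN}.

\begin{lemma}\label{blocks}
Under either hypothesis of Corollary \ref{cor-blocks}, the orbifold $\cX$ has a short diagonal.
\end{lemma}
\begin{proof}
If $E$ is exceptional, then by \eqref{kunneth} the functor $G\mapsto E\boxtimes G$ is fully faithful, and it has both adjoints. As $E$ runs through a full exceptional collection, the images form a semiorthogonal decomposition of $D(\cX\times\cX)$. The images belonging to one block are mutually orthogonal. Grouping them together and decomposing $\cO_\Delta$, we get \eqref{filtration} with $P_n=\cO_\Delta$.

Let $T$ be a tilting complex and $A=\End(T)$. Then $T\boxtimes T^\vee$ identifies $D(\cX\times\cX)$ with the category of perfect complexes of $A$-bimodules. The object $\cO_\Delta$ corresponds to $A$, and the indecomposable projective bimodules correspond to external products. Over $\C$, the projective dimension of the bimodule $A$ equals the global dimension of $A$ \cite{Ha}. The truncations of a projective resolution of length at most $n$ give \eqref{filtration}.
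\end{proof}

\subsection{A cycle of morphisms}
From now on we assume that $\cX$ has a short diagonal. A sum $Q_k=\bigoplus_jF_j\boxtimes G_j$ is a direct summand of $(\bigoplus_j F_j)\boxtimes(\bigoplus_j G_j)$. After adding its complement to $Q_k$ and to $P_k,\dots,P_n$, we may assume that
\[
Q_k=F_k\boxtimes G_k,\qquad 0\leq k\leq n.
\]
Fix $\alpha\colon\cO_\Delta\to P_n$ and $\beta\colon P_n\to\cO_\Delta$ with $\beta\alpha=1$. Let $i\colon Q_0=P_0\to P_n$ and $p\colon P_n\to Q_n$ be the natural maps. For $1\leq k\leq n$ define
\[
\phi_k\colon Q_k\longrightarrow P_{k-1}[1]\longrightarrow Q_{k-1}[1].
\]
The projection formula identifies $\cO_\Delta\otimes{\rm pr}_2^*K$ with $\cO_\Delta\otimes{\rm pr}_1^*K$, so we can also define
\begin{equation}\label{phi0}
\phi_0\colon Q_0\otimes{\rm pr}_2^*K\xrightarrow{\ \beta i\ }\cO_\Delta\otimes{\rm pr}_2^*K=\cO_\Delta\otimes{\rm pr}_1^*K\xrightarrow{\ p\alpha\ }Q_n\otimes{\rm pr}_1^*K.
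\end{equation}
Using \eqref{kunneth}, write each $\phi_k$ as a finite sum $\sum_\mu f_{k\mu}\boxtimes g_{k\mu}$ with homogeneous factors
\begin{align*}
f_{k\mu}&\in\Hom^*(F_k,F_{k-1}), & g_{k\mu}&\in\Hom^*(G_k,G_{k-1})\qquad (1\leq k\leq n),\\
f_{0\mu}&\in\Hom^*(F_0,F_n\otimes K), & g_{0\mu}&\in\Hom^*(G_0\otimes K,G_n).
\end{align*}

We record the action of the $g_{k\mu}$ on cohomology sheaves in a finite quiver. Its vertices are the pairs $(k,d)$ with $\cH^d(G_k)\neq 0$. For $1\leq k\leq n$, its \emph{arrows of type $k$} are the maps
\[
\cH^d(g_{k\mu})\colon\cH^d(G_k)\longrightarrow\cH^{d+\deg g_{k\mu}}(G_{k-1})
\]
with non-zero source and target. Similarly, its \emph{arrows of type $0$} are the maps
\[
\cH^d(g_{0\mu})\colon\cH^d(G_0)\otimes K\longrightarrow\cH^{d+\deg g_{0\mu}}(G_n).
\]

\subsection{The generic representation}
Let $\bk=\C(X)$ and fix a non-zero rational $n$-form $\omega\in\Omega^n_{\bk/\C}$. Let $s$ be a new variable and let $\bL$ be an algebraic closure of $\bk(s)$. The field $\bk(s)$ is the function field of the total space of $K$, and the tautological form is
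\[
\theta=s\,\omega\in\Omega^n_{\bL/\C},\qquad d\theta=ds\wedge\omega\neq 0.
\]
We embed the anticanonical ring in $\bk[s]$ by
\[
R=\bigoplus_{m\geq 0}H^0(\cX,K^{-m})\longrightarrow\bk[s],\qquad g\,\omega^{-m}\mapsto g\,s^m.
\]

Let $y\colon\Spec\bL\to\cX$ be the geometric generic point. It is a flat morphism, and we may view $\theta$ as a basis vector of $y^*K$. Put
\[
V_k^d=y^*\cH^d(G_k),\qquad V_k=\bigoplus_dV_k^d[-d]\cong y^*G_k.
\]
Pulling back the arrows along $y$, and trivializing $y^*K$ by $\theta$, we get a representation $\rho$ of the quiver on the $\bL$-vector spaces $V_k^d$. It is defined over $\bk(s)$. Let $S\subset\bL$ be the $\C$-algebra generated by the traces of all closed paths in $\rho$.

\begin{lemma}\label{traces}
The algebra $S$ is a finitely generated graded subalgebra of $R$. The trace of a closed path on any composition factor of $\rho$ is integral over $S$.
\end{lemma}
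\begin{proof}
A closed path with $m$ arrows of type $0$ gives a morphism of coherent sheaves $\cH\otimes K^m\to\cH$, where $\cH=\cH^d(G_k)$. This morphism descends to the quotient of $\cH$ by its torsion, which is locally free outside a closed substack of codimension at least $2$. Its trace is a section of $K^{-m}$ on the complement, and it extends to $\cX$ because $\cX$ is smooth. The image of this section in $\bk[s]$ is the trace of the path in $\rho$. Hence $S$ is a graded subalgebra of $R$.

For a fixed dimension vector, the traces of closed paths generate the ring of invariants of the space of representations \cite{LP}. This ring is finitely generated, and $S$ is a quotient of it.

Finally, the powers of a closed path are closed paths. By Newton's identities its characteristic polynomial has coefficients in $S$, so its eigenvalues are integral over $S$. Its trace on a composition factor is a sum of some of these eigenvalues.
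\end{proof}

\section{The trace formula}\label{sec-trace}

Let $\mathcal{C}$ be the finite set of closed paths $\gamma=\gamma_0\gamma_1\cdots\gamma_n$ in which $\gamma_k$ is an arrow of type $k$. Paths are composed from right to left.

\begin{proposition}\label{trace-formula}
There are constants $c_\gamma\in\C$ such that, for every choice of $\bL$-bases of the spaces $V_k^d$, the matrices of $\rho$ satisfy
\begin{equation}\label{theta}
\theta=\sum_{\gamma\in\mathcal{C}}c_\gamma\,\tr\big(\rho(\gamma_0)\,d\rho(\gamma_1)\wedge\cdots\wedge d\rho(\gamma_n)\big)\quad\text{in }\Omega^n_{\bL/\C}.
\end{equation}
\end{proposition}

We work on $\cX_\bL=\cX\times\Spec\bL$, and we pull back all objects and morphisms of Section \ref{sec-quiver} along the flat morphism $1\times y\colon\cX_\bL\to\cX\times\cX$ without changing their names. Then $Q_k$ becomes $F_k\otimes_\C V_k$. The object $\cO_\Delta$ becomes the skyscraper sheaf $\cO_y$ of the $\bL$-point $y\in\cX_\bL$, which lies in the open locus where $\cX_\bL$ is a scheme. We regard quasi-coherent sheaves on $\cX_\bL$ as $\cO_\cX\otimes_\C\bL$-modules.

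\subsection{Kodaira--Spencer classes}
Let $D$ be a $\C$-derivation of $\bL$, extended to $\cO_\cX\otimes\bL$ by zero on $\cO_\cX$. For a quasi-coherent sheaf $M$ on $\cX_\bL$, let $J_D(M)$ be $M\oplus M$ with the module structure
\[
f\cdot(m,m')=(fm,\ fm'+D(f)m).
\]
The functor $J_D$ is exact, and there is a functorial exact sequence $0\to M\to J_D(M)\to M\to 0$. Its connecting morphism
\[
\kappa_D(M)\colon M\longrightarrow M[1]
\]
is a natural transformation on the derived category. Given derivations $D_1,\dots,D_n$, we write
\[
\kappa(M)=\kappa_{D_1}(M)\cdots\kappa_{D_n}(M)\colon M\longrightarrow M[n]
\]
for the Yoneda product. It is natural too.

We need to compute these classes in two situations. Suppose first that the terms of a complex $(M,\partial)$ carry additive operators $\nabla$ with $\nabla(fm)=f\nabla m+D(f)m$. Then $m\mapsto(m,\nabla m)$ is a termwise linear splitting of $J_D(M)\to M$. Therefore
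\begin{equation}\label{commutator}
\kappa_D(M)\ \text{ is represented by }\ \pm[\nabla,\partial].
\end{equation}
Here and below, the signs depend only on conventions and degrees.

Next, take $M=\cO_y$. The ideal of $y$ is generated by the functions $g\otimes 1-1\otimes y^*g$, and such a function acts on $J_D(\cO_y)$ by $(m,m')\mapsto(0,-D(y^*g)m)$. Thus $\kappa_D(\cO_y)$ is, up to sign, the tangent vector
\[
D|_\bk\in\operatorname{Der}_\C(\bk,\bL)=y^*T\cX=\Ext^1(\cO_y,\cO_y).
\]
Since $\Ext^*(\cO_y,\cO_y)$ is the exterior algebra of this space, we get
\begin{equation}\label{kappa-point}
\kappa(\cO_y)=\pm\,D_1|_\bk\wedge\cdots\wedge D_n|_\bk.
\end{equation}

\subsection{The class of the filtered object}
Fix bases of the spaces $V_k^d$. A derivation $D$ acts on $\Hom^*_\bL(V_k,V_l)$ by differentiating matrix entries. Hence it acts on
\begin{equation}\label{base-change}
\Hom^*(Q_k,Q_l)=\Hom^*(F_k,F_l)\otimes_\C\Hom^*_\bL(V_k,V_l)
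\end{equation}
through the second factor.

\begin{lemma}\label{kappa-P}
We have $\kappa(P_n)=\pm\, i\circ D_1(\phi_1)\cdots D_n(\phi_n)\circ p$.
\end{lemma}
\begin{proof}
Choose a bounded below injective resolution $I_k$ of $F_k$ in the category of quasi-coherent sheaves on $\cX$. The complex
\[
\mathcal{A}_{lk}=\Hom^\bullet(I_k,I_l)\otimes_\C\Hom^*_\bL(V_k,V_l)
\]
has cohomology \eqref{base-change}. We claim that $P_k$ is represented by a complex
\[
T_k=\Big(\bigoplus_{l\leq k}I_l\otimes_\C V_l,\ \ \partial_I+\delta\Big),\qquad \delta=\sum_{l<l'\leq k}\delta_{ll'},\quad\delta_{ll'}\in\mathcal{A}^1_{ll'},
\]
in such a way that \eqref{filtration} is the triangle of the inclusion $T_{k-1}\subset T_k$. Here $\partial_I$ is induced by the differentials of the $I_l$.

Suppose that $T_{k-1}$ has been constructed. By \eqref{base-change} and the five lemma, the complex $\bigoplus_{l<k}\mathcal{A}_{lk}$, with its differential twisted by $\delta$, computes $\Hom^*(Q_k,P_{k-1})$. Choose a cocycle that represents the connecting morphism of \eqref{filtration}, and take its components as the $\delta_{lk}$. The resulting triangle is isomorphic to \eqref{filtration}, which proves the claim. Note that $\delta_{k-1,k}$ is a cocycle in $\mathcal{A}_{k-1,k}$ with class $\pm\phi_k$.

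Let $\nabla$ act on $I_l\otimes V_l$ by applying $D$ to the coordinates in the chosen basis. It commutes with $\partial_I$, and $[\nabla,\delta]=D(\delta)$. By \eqref{commutator}, the class $\kappa(P_n)$ is represented by $\pm D_1(\delta)\cdots D_n(\delta)$. Each of these $n$ factors strictly lowers the index $l$, which runs from $0$ to $n$. So the only component of the product that can be non-zero is
\[
D_1(\delta_{01})\,D_2(\delta_{12})\cdots D_n(\delta_{n-1,n})\colon\ I_n\otimes V_n\longrightarrow I_0\otimes V_0.
\]
The derivation $D_k$ commutes with the differential of $\mathcal{A}_{k-1,k}$, so $D_k(\delta_{k-1,k})$ is a cocycle with class $\pm D_k(\phi_k)$.
\end{proof}

\subsection{Proof of Proposition \ref{trace-formula}}
For a perfect complex $M$ on $\cX_\bL$, let
\[
\Tr_M\colon\Hom(M,M\otimes K[n])\longrightarrow H^n(\cX,K)\otimes_\C\bL=\bL
\]
be the trace of Serre duality, normalized so that the class of a point with trivial stabilizer has trace $1$. We use three standard properties of it (see \cite{RD} for the last one).
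\begin{enumerate}
\item It is invariant, up to sign, under cyclic permutations of a composition.
\item For $M=F\otimes_\C V$, it is the product of the $\C$-valued trace on $F$ and the supertrace on $V$.
\item For $M=\cO_y$, it is up to sign the contraction $\Lambda^n(y^*T\cX)\otimes y^*K\to\bL$.
\end{enumerate}

View $\theta$ as a morphism $\cO_y\to\cO_y\otimes K$. Property (3) and formula \eqref{kappa-point} give
\[
\theta(D_1,\dots,D_n)=\pm\Tr_{\cO_y}\big(\theta\circ\kappa(\cO_y)\big).
\]
Since $\beta\alpha=1$ and $\kappa$ is natural, we have $\kappa(\cO_y)=\beta\,\kappa(P_n)\,\alpha$. By Lemma \ref{kappa-P} and property (1),
\[
\theta(D_1,\dots,D_n)=\pm\Tr_{Q_n}\big(p\alpha\circ\theta\circ\beta i\circ D_1(\phi_1)\cdots D_n(\phi_n)\big).
\]
The morphism $p\alpha\circ\theta\circ\beta i\colon Q_0\to Q_n\otimes K$ is the pullback of \eqref{phi0}, with ${\rm pr}_2^*K$ trivialized by $\theta$. Now substitute $\phi_k=\sum_\mu f_{k\mu}\boxtimes g_{k\mu}$ and use property (2). The derivations act only on the matrices of the $g_{k\mu}$, so
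\[
\theta(D_1,\dots,D_n)=\sum_{\gamma\in\mathcal{C}}c'_\gamma\,\tr\big(\rho(\gamma_0)\,D_1\rho(\gamma_1)\cdots D_n\rho(\gamma_n)\big).
\]
If the arrow $\gamma_k$ comes from $g_{k\mu_k}$, then $c'_\gamma=\pm\Tr(f_{0\mu_0}f_{1\mu_1}\cdots f_{n\mu_n})\in\C$. This number depends neither on the bases nor on the derivations. The left-hand side is alternating in $D_1,\dots,D_n$, so antisymmetrization gives \eqref{theta} with $c_\gamma=c'_\gamma/n!$. \qed

\section{The main theorem}\label{sec-main}

\subsection{Choice of bases}
The next lemma is classical. We include the proof for completeness.

\begin{lemma}\label{models}
Let $U$ be an absolutely simple finite-dimensional representation of a finite quiver over a field $\bM\supset\C$. Let $\mathfrak{o}\subset\bM$ be either a discrete valuation ring with fraction field $\bM$, or an algebraically closed subfield. If the traces of all closed paths on $U$ lie in $\mathfrak{o}$, then the vertex spaces of $U$ have bases in which all arrows have entries in $\mathfrak{o}$.
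\end{lemma}
\begin{proof}
Let $N$ be the total dimension of $U$, and let $\Lambda\subset\End_\bM(U)$ be the $\mathfrak{o}$-span of all paths, including the vertex idempotents. By Burnside's theorem, some paths $b_1,\dots,b_{N^2}$ form an $\bM$-basis of $\End_\bM(U)$. The trace pairing is non-degenerate, and on $\Lambda$ it takes values in $\mathfrak{o}$. Therefore $\Lambda$ lies in the $\mathfrak{o}$-span of the dual basis.

In the first case it follows that $\Lambda$ is a finitely generated $\mathfrak{o}$-module. For any non-zero $u\in U$, the module $\Lambda u$ is then a lattice in $U$ stable under all paths. It is the direct sum of its vertex components, and we choose $\mathfrak{o}$-bases of these.

In the second case $\dim_\mathfrak{o}\Lambda=N^2$, so $\Lambda\otimes_\mathfrak{o}\bM=\End_\bM(U)$. Hence $\Lambda$ is central simple over $\mathfrak{o}$, and so it is a matrix algebra. Its simple module is an $\mathfrak{o}$-form of $U$.
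\end{proof}

Let $\rho^{(1)},\dots,\rho^{(r)}$ be the factors of a composition series of $\rho$ over $\bL$. Any bases of their vertex spaces lift to bases of the $V_k^d$. In these bases the matrices of $\rho$ and their differentials are block triangular, so only the diagonal blocks contribute to \eqref{theta}. Differentiating, we get
\begin{equation}\label{dtheta}
d\theta=\sum_{j=1}^r\sum_{\gamma\in\mathcal{C}}c_\gamma\,\tr\big(d\rho^{(j)}(\gamma_0)\wedge d\rho^{(j)}(\gamma_1)\wedge\cdots\wedge d\rho^{(j)}(\gamma_n)\big)
\end{equation}
for every choice of bases of the composition factors.

\subsection{Bigness of the anticanonical bundle}
\begin{proposition}\label{big}
The algebra $S$ has transcendence degree $n+1$ over $\C$. In particular, $-(K_X+B)$ is big.
\end{proposition}
\begin{proof}
Let $\mathfrak{o}$ be the algebraic closure in $\bL$ of the fraction field of $S$. By Lemmas \ref{traces} and \ref{models}, we can choose the bases in \eqref{dtheta} so that all matrix entries lie in $\mathfrak{o}$. Then $d\theta$ is in the image of $\Omega^{n+1}_{\mathfrak{o}/\C}$. Since $d\theta\neq 0$, the transcendence degree of $\mathfrak{o}$ is $n+1$. Since $S\subset R$, the divisor $-(K_X+B)$ has Iitaka dimension $n$.
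\end{proof}

\subsection{Discrepancies}
Let $w$ be a divisorial valuation of a function field over $\C$, that is, the order of vanishing along a prime divisor on a normal model. For a non-zero form $\eta$ of top degree, we write $\ord_w\eta$ for its order along that divisor. If $w'$ lies over $w$ in a finite extension, with ramification index $e$, then $w'$ is divisorial and the Hurwitz formula reads
\begin{equation}\label{hurwitz}
\ord_{w'}\eta+1=e\,(\ord_w\eta+1).
\end{equation}

\begin{lemma}\label{regular}
Let $\bM\subset\bL$ be a finite extension of $\bk(s)$, and let $w$ be a divisorial valuation of $\bM$ that is non-negative on $S$. Then $\ord_w d\theta+1>0$.
\end{lemma}
\begin{proof}
By \eqref{hurwitz} we may replace $\bM$ by a finite extension. So we may assume that the composition series of $\rho$ is defined over $\bM$. Its factors are then absolutely simple. The valuation ring $\mathfrak{o}$ of $w$ is integrally closed in $\bM$ and contains $S$. By Lemma \ref{traces}, it contains the traces of all closed paths on each factor. By Lemma \ref{models}, we can choose the bases in \eqref{dtheta} so that all entries lie in $\mathfrak{o}$. Thus $d\theta$ is a linear combination of forms $dh_0\wedge\cdots\wedge dh_n$ with $h_k\in\mathfrak{o}$, and it has no pole at $w$.
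\end{proof}

Since $S$ is finitely generated, we can fix $m\geq 2$ such that $m(K_X+B)$ is Cartier and the Veronese subalgebra $\bigoplus_jS_{jm}$ is generated by $S_m$. Proposition \ref{big} shows that $S_m\neq 0$. Take $K_X=\operatorname{div}(\omega)$. A non-zero element $gs^m\in S_m$ then defines the effective divisor $\operatorname{div}(g)-m(K_X+B)$. In this way we get a linear system
\[
|S_m|\subset|-m(K_X+B)|.
\]

Let $f\colon Y\to X$ be a resolution and $E\subset Y$ a prime divisor. Let $c_E$ be the coefficient of $E$ in $f^*(K_X+B)$, and put
\[
A_E=\ord_E\omega+1-c_E,\qquad b_E=\frac{1}{m}\min_{Z\in|S_m|}\ord_E(f^*Z).
\]
The number $A_E$ is the log discrepancy of $E$ with respect to $(X,B)$.

\begin{proposition}\label{klt}
We have $A_E>b_E$ for every $E$.
\end{proposition}
\begin{proof}
Put
\[
\nu=\min\{\ord_E g\ :\ 0\neq gs^m\in S_m\}=m(b_E+c_E).
\]
Let $t\in\bk$ be a uniformizer for $E$, and choose $\tau\in\bL$ with $\tau^m=t$. On a normal model $Y'$ of $\bk(\tau)$ there is a prime divisor $E'$ over $E$, with uniformizer $\tau$ and ramification index $m$. Put $u=s\tau^\nu$. Then $\bM=\bk(\tau,s)$ is the function field of $Y'\times\Spec\C[u]$. Let $w$ be the valuation of the divisor $E'\times\Spec\C[u]$.

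For $gs^m\in S_m$ we have $gs^m=g\,t^{-\nu}u^m$, so $w(gs^m)\geq 0$. The $m$-th power of any homogeneous element of $S$ is a polynomial in elements of $S_m$. Hence $w$ is non-negative on $S$.

The field $\bk(\tau)$ has transcendence degree $n$, so $d\tau\wedge\omega=0$ and
\[
d\theta=ds\wedge\omega=\tau^{-\nu}\,du\wedge\omega.
\]
Applying \eqref{hurwitz} to $\omega$, we get
\[
\ord_wd\theta+1=m(\ord_E\omega+1)-\nu=m(A_E-b_E).
\]
The left-hand side is positive by Lemma \ref{regular}.
\end{proof}

\subsection{Proofs of the theorem and the corollaries}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f\colon Y\to X$ be a log resolution of the pair $(X,B)$ and of the linear system $|S_m|$. By Bertini's theorem, a general $Z\in|S_m|$ satisfies
\[
f^*Z=Z'+m\sum_Eb_E\,E,
\]
where $Z'$ is smooth and $Z'+\sum_E E$ has simple normal crossings. Here $E$ runs over the exceptional divisors and the strict transforms of the components of $B$ and of the fixed part of $|S_m|$. Therefore
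\[
f^*\Big(K_X+B+\frac{1}{m}Z\Big)=K_Y+\frac{1}{m}Z'+\sum_E(1-A_E+b_E)\,E.
\]
By Proposition \ref{klt}, and since $m\geq 2$, all the coefficients are less than $1$. So $(X,B+Z/m)$ is klt. We also have $K_X+B+Z/m\sim_\Q 0$.

By Proposition \ref{big} we can write $-(K_X+B)\sim_\Q H+N$ with $H$ ample and $N$ effective. For a small rational $\varepsilon>0$, put
\[
B'=\frac{1-\varepsilon}{m}\,Z+\varepsilon N.
\]
The variety $X$ is $\Q$-factorial, and the klt condition is open in the coefficients, so $(X,B+B')$ is klt. The divisor $-(K_X+B+B')\sim_\Q\varepsilon H$ is ample.
\end{proof}

Corollary \ref{cor-blocks} follows from Theorem \ref{main}, Lemma \ref{blocks} and the properties of orbifolds of Fano type recalled in the introduction.

\begin{proof}[Proof of Corollary \ref{cor-mini}]
By the additivity of Hochschild homology, the length of a full exceptional collection on $X$ is the sum of the Betti numbers. All even Betti numbers $b_0,\dots,b_{2n}$ are positive. Hence a minifold has the Betti numbers of $\PP^n$, and its Picard number is $1$. Its collection has $n+1$ blocks of size one, so $-K_X$ is big by Corollary \ref{cor-blocks}, and therefore ample. Fano manifolds of a given dimension form finitely many deformation families \cite{KMM}.

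Suppose now that $X$ has the Betti numbers of $\PP^n$. If it has a full exceptional collection, then it is a minifold, so it is Fano. If its quantum cohomology is generically semi-simple, then it is rationally connected, as we saw in the introduction. Since its Picard number is $1$, it is again Fano.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-curves}]
If an orbifold curve has a short diagonal, then $\deg(K_X+B)<0$ by Theorem \ref{main}. This forces $X=\PP^1$, with at most three orbifold points, whose orders satisfy the stated inequality. Conversely, such an orbifold has a tilting bundle with hereditary endomorphism algebra \cite{GL}, so Lemma \ref{blocks} applies.
\end{proof}

\section{Examples}\label{sec-ex}

\subsection{The orbifold $\PP^1_{2,2,2}$}
Let $W=\C^2$ and let $\Gamma\subset\operatorname{SL}(W)$ be the quaternion group. Then $\PP^1_{2,2,2}$ is the quotient stack of $\PP(W)$ by $\Gamma/\{\pm1\}$. Inducing the Koszul resolution of the diagonal of $\PP(W)$, we get
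\[
0\longrightarrow\big(W\otimes\cO(-1)\big)\boxtimes\big(W^*\otimes\cO(-1)\big)\longrightarrow\bigoplus_\psi(\psi\otimes\cO)\boxtimes(\psi^{-1}\otimes\cO)\longrightarrow\cO_\Delta\longrightarrow 0,
\]
where $\psi$ runs over the four characters of $\Gamma$. The quiver of Section \ref{sec-quiver} is the double of the affine Dynkin diagram of type $D_4$, and the dimension vector of $\rho$ is the imaginary root $(2;1,1,1,1)$. This is the affine root system attached to $\PP^1_{2,2,2}$ in \cite{MST}.

The anticanonical ring is $\C[x_1,x_2]^\Gamma$, and $\theta$ is a multiple of $x_1dx_2-x_2dx_1$. Propositions \ref{big} and \ref{klt} reflect two familiar facts: the Kleinian singularity $W/\Gamma$ is a surface, and $dx_1\wedge dx_2$ is regular on its resolutions.

\subsection{Sharpness}\label{sharp}
The number of blocks in Corollary \ref{cor-blocks} cannot be increased. The blow-up of $\PP^2$ at nine general points has a full exceptional collection with four blocks, and its anticanonical bundle is not big. The line with $r\geq 4$ orbifold points of order $2$ has a full exceptional collection with three blocks \cite{GL}, and its canonical bundle is nef. Taking products with projective spaces, we get varieties in every dimension $n\geq 2$, and orbifolds in every dimension $n\geq 1$, that have $n+2$ blocks and are not of Fano type.

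The conclusion of Theorem \ref{main} cannot be improved to ampleness or nefness of $K^{-1}$, because every Hirzebruch surface has a short diagonal \cite{HHL}.

\begin{remark}
The length of the filtration is used only in Lemma \ref{kappa-P}, where it forces each derivative to fall on a map between consecutive steps. These maps come from global morphisms on $\cX\times\cX$, which is why their traces have no poles. For a longer filtration, the components $\delta_{ll'}$ with $l'-l>1$ also contribute. They are constructed only at the generic point, so Lemma \ref{traces} does not apply to them.
\end{remark}

\end{document}
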